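\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\pair}[2]{\langle #1\,|\,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Soliton resolution for the radial cubic NLS in $\R^4$]{Soliton resolution for the radial energy-critical Schr\"odinger equation in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions of the focusing cubic Schr\"odinger equation on $\R^4$ that stay bounded in $\dot H^1$. We show that every such solution, whatever its size, decomposes continuously in time into radiation and at most one modulated ground state. The proof rests on a scale-invariant virial functional which is monotone without any restriction on the energy.
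\end{abstract}

\maketitle

\section{Introduction}

The soliton resolution conjecture predicts that a bounded solution of a nonlinear dispersive equation eventually splits into decoupled solitons and radiation. In this paper we prove it for radial solutions of the focusing energy-critical Schr\"odinger equation in four dimensions,
\begin{equation}\label{NLS}
iu_t+\Delta u+|u|^2u=0,\qquad u(0)=u_0\in\dot H^1(\R^4).
\end{equation}
All functions on $\R^4$ will be radial, and we integrate them against $r^3\,dr$. The conserved energy
\[
E(u)=\int_0^\infty\Big(\frac12|u_r|^2-\frac14|u|^4\Big)r^3\,dr
\]
and the $\dot H^1$ norm are invariant under the scaling $u\mapsto\mu u(\mu^2t,\mu r)$ of the equation. The nonzero radial static solutions are the ground states, or bubbles, $e^{i\theta}W_\la$, where
\[
W(r)=(1+r^2/8)^{-1},\qquad W_\la(r)=\la^{-1}W(r/\la).
\]

The energy-critical Schr\"odinger equation is well understood up to the energy of $W$. Kenig and Merle \cite{KM} proved scattering below the ground state for radial data in dimensions $3$, $4$, $5$. Data without symmetry were treated by Killip, Visan \cite{KV} for $d\ge5$, by Dodson \cite{D} for $d=4$, and recently by Su, Zhao \cite{SZ} for $d=3$. For the threshold energy see Duyckaerts, Merle \cite{DM}, and for energies slightly above it in three dimensions see Nakanishi, Roy \cite{NR}. Jendrej \cite{J} constructed solutions with two bubbles for $d\ge7$.

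At arbitrary energy, resolution is known for the radial energy-critical wave equation, see Duyckaerts, Kenig, Merle \cite{DKM1}, \cite{DKM2}, their work with Martel \cite{DKMM}, and Jendrej, Lawrie \cite{JL}. These proofs use finite speed of propagation. It is also known for the radial heat equation \cite{A}, where the energy is dissipated, and for certain self-dual Schr\"odinger models \cite{KKO}, \cite{KK}. For non-integrable Schr\"odinger equations with a power nonlinearity, the large data results that we are aware of, beginning with Tao \cite{T}, separate a free wave from a weakly localized remainder but do not identify that remainder. For \eqref{NLS} we obtain the following description.

\begin{thm}\label{main}
Let $u$ be a radial solution of \eqref{NLS} with maximal forward time of existence $T_+$, and suppose that
\begin{equation}\label{bdd}
K:=\sup_{0\le t<T_+}\|u(t)\|_{\dot H^1}<\infty .
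\end{equation}
\begin{enumerate}
\item[(i)] If $T_+=\infty$, there is $u_+\in\dot H^1$ such that, as $t\to\infty$, either $u(t)=e^{it\Delta}u_++o_{\dot H^1}(1)$, or
\[
u(t)=e^{it\Delta}u_++e^{i\theta(t)}W_{\la(t)}+o_{\dot H^1}(1),\qquad \la(t)=o(\sqrt t\,).
\]
\item[(ii)] If $T_+<\infty$, there is $u^*\in\dot H^1$ such that, as $t\to T_+$,
\[
u(t)=u^*+e^{i\theta(t)}W_{\la(t)}+o_{\dot H^1}(1),\qquad \la(t)=o\big(\sqrt{T_+-t}\,\big).
\]
\end{enumerate}
The functions $\la>0$ and $\theta$ are $C^1$ near $T_+$, and $\int^{T_+}(\dot\la^2+\la^2\dot\theta^2)\,dt<\infty$.
\end{thm}

No smallness, finite mass, or additional regularity is assumed. The hypothesis \eqref{bdd} is the customary one for energy-critical equations, cf.\ \cite{JL}. The theorem says more than the conjecture, which allows any finite number of bubbles. In particular, the solutions of \cite{J} have no radial counterpart in $\R^4$. A parabolic precedent for the absence of bubble towers is van der Hout's theorem \cite{H} on the harmonic map heat flow.

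Our starting point is the rigidity argument of Lawrie and Schlag \cite{LS} for wave maps exterior to a ball. They add two virial-type identities, neither of which has a sign, and choose the relative weight so that the sum is coercive on the entire energy space. This frees the Kenig--Merle method from its energy threshold. To verify coercivity they pass to the variable $\log r$, in which the relevant ODE is autonomous. We apply the same idea to \eqref{NLS}. The classical virial identity involves $\|\nabla u\|_2^2-\|u\|_4^4$, which changes sign near $W$. We combine instead the virial of $\nabla u$ with the virial of $u$ weighted by $|u|^2$, and find that
\begin{equation}\label{key}
\frac{d}{dt}\,\Im\int_0^\infty\Big(\frac12\,\bar u_r\,ru_{rr}-\frac34\,|u|^2\,\bar u\,ru_r\Big)r^3\,dr
=\int_0^\infty\Big(|u_t|^2+2\big(\Im\bar uu_r\big)^2\Big)r^3\,dr
\end{equation}
for all radial Schwartz solutions. The right-hand side vanishes only on static solutions, and so it can play the part of the dissipation in a heat flow. In the variable $\log r$, the functional in \eqref{key} is a combination of two of the Zakharov--Shabat \cite{ZS} conserved quantities of the cubic equation on the line. The cancellation behind \eqref{key} is an instance of the recursion between their gradients, see Magri \cite{M}. We check it by hand and use no integrability theory.

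The functional in \eqref{key} is not bounded on bounded subsets of $\dot H^1$. A cutoff in space or frequency produces errors that need not be integrable in time when a bubble is present. We therefore truncate by subtracting a term which is \emph{quadratic in $E'(u)$}, so that every error is again quadratic in $u_t$. The outcome is a global space-time bound for $u_t$, proved in Section~\ref{sec:rigid}. In Section~\ref{sec:cc} we show that such a bound forces $E'(u)$ to scatter, which reduces the resolution to elliptic compactness. Section~\ref{sec:one} excludes a second bubble by a phase-space analysis of the static ODE.

The same bound yields a Liouville theorem. We call $u_+$, respectively $u^*$, the radiation of $u$ at $T_+$. The radiation at the backward endpoint $T_-$ is defined by time reversal.

\begin{thm}\label{liouville}
Let $u$ be a radial solution of \eqref{NLS} which is bounded in $\dot H^1$ on its maximal interval $(T_-,T_+)$. If its radiation vanishes at both endpoints, then $u\equiv0$ or $u\equiv e^{i\theta}W_\la$ for constants $\theta,\la$. This applies to every radial solution whose full trajectory is precompact in $\dot H^1$ modulo scaling.
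\end{thm}

The identity \eqref{key} uses the radial symmetry, the critical scaling, and the fact that the nonlinearity is cubic. We make no claim about other dimensions, nonradial data, or solutions violating \eqref{bdd}. Both alternatives in (i) occur, as small data and $W$ show. We do not address the existence of solutions as in (ii).

\section{Well-posedness and the logarithmic variable}

We use the following standard local theory.

\begin{prop}\label{lwp}
For radial $u_0\in\dot H^1$, the problem \eqref{NLS} has a unique maximal solution $u\in C((T_-,T_+);\dot H^1)$ lying in $L^6(I\times\R^4)$ for each compact interval $I\subset(T_-,T_+)$. It is radial. If $u_{0,n}\to u_0$ in $\dot H^1$, the corresponding solutions exist on $I$ for large $n$ and converge to $u$ in $C(I;\dot H^1)$. If $u_0$ is a Schwartz function, then $u$ is smooth in time with values in the Schwartz class.
\end{prop}

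\begin{proof}
For existence, uniqueness and continuous dependence see \cite{CW}, \cite[Section~2]{KM} and \cite{TV}. The $H^k$ norms propagate by the Strichartz estimates and
\[
\||u|^2u\|_{L^{3/2}_tW^{k,3/2}_x}\lesssim\|u\|^2_{L^6_{t,x}}\|u\|_{L^3_tW^{k,3}_x},
\]
applied on finitely many intervals on which the $L^6_{t,x}$ norm is small. Then $u$ and its derivatives are bounded on $I\times\R^4$, and Gronwall's inequality controls $\|x^\alpha\p^\beta u\|_2$ by induction on $|\alpha|$.
\end{proof}

In particular, if $T_+<\infty$, then $u(t)$ has no strong limit in $\dot H^1$ as $t\to T_+$.

Set $r=e^s$ and $w(s)=e^su(e^s)$, and write $'$ for $\p_s$. Then
\[
\|u\|_{\dot H^1}^2=\int_\R(|w'|^2+|w|^2)\,ds,\qquad \|u\|_4^4=\int_\R|w|^4\,ds,\qquad \Delta u=e^{-3s}(w''-w).
\]
Thus $u\mapsto w$ is an isometry of the radial subspace of $\dot H^1$ onto $H^1:=H^1(\R)$. It takes $W_\la$ to $Q(\cdot-\log(\sqrt8\la))$, where $Q(s):=\sqrt2/\cosh s$. Define
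\[
\NN(w):=|w|^2w,\qquad f=f(w):=-w''+w-\NN(w),\qquad F:=e^{-s}f .
\]
Equation \eqref{NLS} becomes
\begin{equation}\label{weq}
w_t=-ie^{-2s}f=-ie^{-s}F .
\end{equation}
We write $\pair ab:=\Re\int\bar ab\,ds$, $D:=-i\p_s$, and $\jb\xi:=(1+\xi^2)^{1/2}$. The Fourier transform is unitary, and $\|a\|_{H^{-1}}=\|\jb\xi^{-1}\hat a\|_2$. Recall that $H^1\subset L^\infty$ is an algebra and that multiplication by $H^1$ functions is bounded on $H^{-1}$. Hence $\|f\|_{H^{-1}}\lesssim\|w\|_{H^1}+\|w\|_{H^1}^3$, every solution satisfies $w\in C_tH^1\cap C^1_tH^{-1}_{\mathrm{loc}}$, and polynomials in $w,\bar w$ may be differentiated in time in $H^{-1}_{\mathrm{loc}}$ by the Leibniz rule.

Our measure of the size of $u_t$ is
\[
\La(t):=\|F(t)\|_{H^{-1}}\in[0,\infty].
\]
This is a weakened form of $\|F(t)\|_{L^2(\R)}=\|u_t(t)\|_{2}$. The integral $\int\La^2\,dt$ is scale invariant. By \eqref{weq}, if $\zeta\in H^1$ is supported in $[\si-1,\si+1]$, then
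\begin{equation}\label{wt}
\Big|\int w_t\,\zeta\,ds\Big|\lesssim e^{-\si}\La(t)\|\zeta\|_{H^1}.
\end{equation}

We need one estimate for free waves. Its two parts are Kato smoothing \cite{KY} and the radial $L^2_tL^\infty_x$ bound of Guo, Li, Nakanishi, Yan \cite{GLNY}. We include the short proof.

\begin{lem}\label{linear}
Let $\phi_0$ be a radial Schwartz function on $\R^4$, and put $\phi(t)=e^{it\Delta}\phi_0$ and $\Phi(t,s):=\phi(t,e^s)$. Then
\[
\int_\R\big(\|\Phi(t)\|_{L^\infty_s}^2+\|\Phi'(t)\|_{L^2_s}^2\big)\,dt\lesssim\|\phi_0\|_{\dot H^1}^2 .
\]
\end{lem}

\begin{proof}
Let $B(x)=2J_1(x)/x$, with $J_1$ the Bessel function. It is smooth, $B(0)=1$, and $|B(x)|+|\p_xB(x)|\lesssim\jb x^{-3/2}$. By Fourier inversion,
\[
\phi(t,r)=\int_0^\infty e^{-it\omega}B(r\sqrt\omega)\,h(\omega)\,d\omega,\qquad h(\omega)=c\,\omega\,\hat\phi_0(\sqrt\omega),
\]
and $\|h\|_{L^2(d\omega)}\simeq\|\phi_0\|_{\dot H^1}$. Since $x\p_xB\in L^2(dx/x)$, Plancherel's theorem in $t$ gives the bound on $\Phi'$. Next write $B=e^{-x^2}+B_1$. The contribution of $e^{-x^2}$ is the Poisson integral, at height $r^2$, of $\phi(\cdot,0)\in L^2_t$. Its supremum over $r$ is controlled by the Hardy--Littlewood maximal function. Both $B_1$ and $x\p_xB_1$ lie in $L^2(dx/x)$, so the contribution of $B_1$ is bounded in $L^2_tH^1_s\subset L^2_tL^\infty_s$.
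\end{proof}

\section{Concentration compactness}\label{sec:cc}

Throughout this section $u$ is a radial solution satisfying \eqref{bdd} and
\begin{equation}\label{diss}
\int_0^{T_+}\La(t)^2\,dt<\infty .
\end{equation}
We show in the next section that \eqref{diss} follows from \eqref{bdd}. Implicit constants may depend on $K$.

\begin{prop}\label{resolution}
There are a function $u_\rad$, equal to a free wave $e^{it\Delta}u_+$ if $T_+=\infty$ and to a fixed $u^*\in\dot H^1$ if $T_+<\infty$, an integer $N\ge0$, and real $C^1$ functions $s_k,\theta_k$, $1\le k\le N$, defined near $T_+$, with the following properties. Let $w_\rad:=e^su_\rad(e^s)$. As $t\to T_+$,
\begin{equation}\label{decomp}
\Big\|w-w_\rad-\sum_{k=1}^Ne^{i\theta_k}Q(\cdot-s_k)\Big\|_{H^1}\to0,\qquad s_{k+1}-s_k\to\infty,
\end{equation}
and
\begin{equation}\label{mod}
|\dot s_k|+|\dot\theta_k|\lesssim e^{-s_k}\La .
\end{equation}
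If $T_+<\infty$, then $N\ge1$. If $N\ge1$, then $e^{s_N}$ is $o(\sqrt t\,)$, respectively $o(\sqrt{T_+-t}\,)$, and $\sup_{s\le s_N+2}|w_\rad|\to0$.
\end{prop}

The proof uses two lemmas. The first is the radial case of Struwe's global compactness theorem \cite{St}, here for complex-valued functions.

\begin{lem}\label{PS}
Let $w_n$ be bounded in $H^1$.
\begin{enumerate}
\item[(a)] If $w_n\rightharpoonup q$, then $f(w_n)\rightharpoonup f(q)$ in $H^{-1}$, and $f(w_n)-f(q)-f(w_n-q)\to0$ in $L^2$.
\item[(b)] If $f(w_n)\to0$ in $H^{-1}$, then along a subsequence
\[
w_n=\sum_{k=1}^Ne^{i\theta_k}Q(\cdot-s_{k,n})+o_{H^1}(1),\qquad s_{k+1,n}-s_{k,n}\to\infty,
\]
for some $N\ge0$. In particular $\|w_n\|^2_{H^1}\to N\|Q\|_{H^1}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), $w_n\to q$ boundedly and locally uniformly. The last expression is $O(|q|\,|w_n-q|)$ pointwise, so dominated convergence applies.

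For (b), first let $q\in H^1$ be a nonzero solution of $f(q)=0$. The first integrals $\Im\bar qq'$ and $|q'|^2-|q|^2+\frac12|q|^4$ vanish. At a maximum point of $|q|$ this forces $q'=0$ and $|q|=\sqrt2$. By ODE uniqueness, $q=e^{i\theta}Q(\cdot-s_0)$.

If $\|w_n\|_\infty\to0$, then $\|w_n\|_{H^1}^2=\pair{f(w_n)}{w_n}+\|w_n\|_4^4\to0$. Otherwise a subsequence of translates has a nonzero weak limit, which by (a) we may take to be $e^{i\theta}Q$. Subtract the corresponding translates of this limit. By (a) the remainder again satisfies the hypothesis of (b), and its squared norm has dropped by $\|Q\|^2_{H^1}+o(1)$. Hence the procedure stops after finitely many steps. At each step the remainder tends weakly to zero when viewed from any earlier center, so the next center diverges from all of them.
\end{proof}

The second lemma concerns the $\dot H^1$ gradient of the energy,
\[
v:=u-(-\Delta)^{-1}(|u|^2u),\qquad \|v\|_{\dot H^1}=\|f(w)\|_{H^{-1}} .
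\]
It vanishes on each bubble, and it scatters even when $u$ does not.

\begin{lem}\label{radiation}
The function $e^{-it\Delta}v(t)$ converges in $\dot H^1$ as $t\to T_+$.
\end{lem}

\begin{proof}
Let $\phi,\Phi$ be as in Lemma~\ref{linear}, and let $(\cdot,\cdot)$ denote the real inner product of $\dot H^1$. Then
\[
(v,\phi)=(u,\phi)-\pair{\NN(w)}{e^s\Phi}.
\]
By \eqref{NLS} and $\phi_t=i\Delta\phi$,
\[
\frac d{dt}(u,\phi)=\Re\int\overline{i|u|^2u}\,(-\Delta\phi)\,r^3\,dr=\pair{\NN(w)}{e^s\Phi_t}.
\]
This cancels the term in $\frac d{dt}(v,\phi)$ in which the derivative falls on $\Phi$. Since $\p_t\NN(w)=2|w|^2w_t+w^2\bar w_t$ and $e^sw_t=-iF$, we obtain
\begin{equation}\label{vphi}
(v,\phi)\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\pair{iF}{2|w|^2\Phi+w^2\bar\Phi}\,dt .
\end{equation}
Here
\[
\|2|w|^2\Phi+w^2\bar\Phi\|_{H^1}\lesssim K^2\big(\|\Phi\|_\infty+\|\Phi'\|_2\big).
\]
To justify \eqref{vphi}, insert a cutoff $\chi(s/n)$, with $\chi\in C_c^\infty$ equal to $1$ near $0$, before differentiating $\pair{\NN(w)}{e^s\Phi}$. Integrate in time and let $n\to\infty$, using the last bound, \eqref{diss} and dominated convergence.

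Lemma~\ref{linear} and duality now give
\[
\|e^{-it_2\Delta}v(t_2)-e^{-it_1\Delta}v(t_1)\|_{\dot H^1}\lesssim K^2\|\La\|_{L^2(t_1,t_2)} .
\]
By \eqref{diss}, this tends to zero as $t_1,t_2\to T_+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{resolution}]
We first define $u_\rad$ so that $\tilde w:=w-w_\rad$ satisfies
\begin{equation}\label{tildePS}
\|f(\tilde w(t))\|_{H^{-1}}\to0\qquad\text{as }t\to T_+ .
\end{equation}

If $T_+=\infty$, let $u_+$ be the limit in Lemma~\ref{radiation}. By the dispersive estimate and density, $\|u_\rad(t)\|_4\to0$. Hence also $\|w_\rad\|_\infty^3\lesssim\|w_\rad\|_4^2\|w_\rad'\|_2\to0$. With $\tilde u=u-u_\rad$ we have
\[
\tilde u-(-\Delta)^{-1}(|\tilde u|^2\tilde u)=(v-u_\rad)+(-\Delta)^{-1}(|u|^2u-|\tilde u|^2\tilde u).
\]
Both terms on the right tend to zero in $\dot H^1$, the second because $L^{4/3}(\R^4)\subset\dot H^{-1}$. This is \eqref{tildePS}.

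If $T_+<\infty$, then $w$ is bounded in $H^1$ and, by \eqref{weq}, Lipschitz in time with values in $H^{-1}_{\mathrm{loc}}$. So it has a weak limit $w^*=:w_\rad$ at $T_+$. By Lemma~\ref{radiation}, $f(w(t))$ converges strongly in $H^{-1}$. Lemma~\ref{PS}(a) identifies the limit as $f(w^*)$ and then yields \eqref{tildePS}.

By Lemma~\ref{PS}(b), every limit point at $T_+$ of the bounded continuous function $\|\tilde w(t)\|_{H^1}^2/\|Q\|^2_{H^1}$ is an integer. It therefore converges to an integer $N$. If $T_+<\infty$, then $N\ge1$, since $u$ has no strong limit. As Lemma~\ref{PS}(b) applies to every sequence $t_n\to T_+$, we obtain \eqref{decomp} with some parameters $\tilde s_k(t),\tilde\theta_k(t)$, not necessarily continuous. If $T_+<\infty$, then $|\tilde s_k|\to\infty$ because $\tilde w\rightharpoonup0$. Thus in both cases
\begin{equation}\label{local}
e^{-i\tilde\theta_k}w(t,\cdot+\tilde s_k)\to Q\qquad\text{locally uniformly}.
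\end{equation}

To choose better parameters, fix a nonzero even function $0\le\zeta_0\in C_c^\infty((-1,1))$, let $\zeta(s)=s\zeta_0(s)$, and put
\[
\Psi(t,\si):=\int|w(t,s)|^2\zeta(s-\si)\,ds .
\]
This is a $C^1$ function, and $|\p_t\Psi|\lesssim e^{-\si}\La$ by \eqref{wt}. We have $\int Q^2\zeta=0$ and $\int(Q^2)'\zeta<0$. By \eqref{local} there is $\delta_0>0$ such that, for $t$ near $T_+$, the function $\Psi(t,\cdot)$ has exactly one zero $s_k(t)$ within distance $\delta_0$ of $\tilde s_k(t)$. Moreover $s_k-\tilde s_k\to0$ and $|\p_\si\Psi(t,s_k)|\gtrsim1$.

Two sums of $N$ widely separated bubbles which are close in $L^\infty$ have close ordered centers. Since $\tilde w$ is continuous, it follows that $s_k$ agrees locally in time with the zero furnished by the implicit function theorem. Hence $s_k$ is $C^1$ and $|\dot s_k|\lesssim e^{-s_k}\La$. Let $\theta_k$ be a continuous argument of
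\[
\int w(t,s)\zeta_0(s-s_k)\,ds=e^{i\tilde\theta_k}\int Q\zeta_0\,ds+o(1).
\]
Then \eqref{decomp} holds, and \eqref{wt} gives the rest of \eqref{mod}.

Finally, by \eqref{mod},
\[
|e^{s_k(t_2)}-e^{s_k(t_1)}|\lesssim|t_2-t_1|^{1/2}\|\La\|_{L^2(t_1,t_2)} .
\]
If $T_+=\infty$, divide by $\sqrt{t_2}$ and let first $t_2$ and then $t_1$ tend to infinity. This gives $e^{s_k}=o(\sqrt t\,)$. If $T_+<\infty$, then $e^{s_k}$ has a finite limit, which is zero because $|s_k|\to\infty$. Letting $t_2\to T_+$ gives $e^{s_k}=o(\sqrt{T_+-t}\,)$. The last assertion of the proposition follows from $\|w_\rad\|_\infty\to0$ in the first case and from $w^*(-\infty)=0$ in the second.
\end{proof}

\section{The rigidity argument}\label{sec:rigid}

We now prove \eqref{diss}. Implicit constants in this section are absolute.

\begin{prop}\label{rigid}
Let $u$ be a radial solution of \eqref{NLS} with $\|u(t)\|_{\dot H^1}\le K$ on $[t_1,t_2]$. Then
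\begin{equation}\label{morawetz}
\int_{t_1}^{t_2}\La(t)^2\,dt\lesssim(1+K)^3\big(\|f(t_1)\|_{H^{-1}}+\|f(t_2)\|_{H^{-1}}\big)\lesssim(1+K)^6 .
\end{equation}
\end{prop}

It will suffice to consider radial Schwartz solutions. For these, $w$, $w_t$ and all their $s$-derivatives are $O(e^s)$ as $s\to-\infty$ and decay faster than any exponential as $s\to\infty$. The same holds for $f=ie^{2s}w_t$, with $O(e^{3s})$ at $-\infty$. This justifies the integrations by parts below. Set
\[
j:=\Im\bar ww',\qquad V_1:=\frac12\pair{(1+D^2)w}{Dw},\qquad V_2:=\int|w|^2j\,ds=\pair{\NN(w)}{Dw}.
\]
In the original variable,
\[
V_1=\frac12\Im\int\bar u_ru_{rr}\,r^4\,dr,\qquad V_2=\Im\int|u|^2\bar uu_r\,r^4\,dr,\qquad j=r^3\Im\bar uu_r .
\]

\begin{lem}\label{virial}
Every radial Schwartz solution satisfies $\pair{Df}{w_t}=\int e^{-2s}|f|^2\,ds$ and
\begin{align}
\dot V_1&=\pair{Df}{w_t}+\pair{D\NN(w)}{w_t},\label{V1}\\
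\dot V_2&=-\frac83\int e^{-2s}j^2\,ds+\frac43\pair{D\NN(w)}{w_t}.\label{V2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{weq},
\[
\pair{Df}{w_t}=\frac12\int e^{-2s}(|f|^2)'\,ds=\int e^{-2s}|f|^2\,ds .
\]
Identity \eqref{V1} follows from $(1+D^2)w=f+\NN(w)$. With $\rho=|w|^2$, one integration by parts gives
\[
\dot V_2=\pair{2jw+\rho Dw+D(\rho w)}{w_t}.
\]
Since $\bar ww'=\frac12\rho'+ij$, we have $\rho'w=2\rho w'-2ijw$, and therefore $D(\rho w)=3\rho Dw-2jw$. Eliminating $\rho Dw$,
\[
\dot V_2=\frac43\pair{D\NN(w)}{w_t}+\frac83\pair{jw}{w_t}.
\]
Finally, $j'=\Im\bar ww''=-\Im\bar wf$, so that
\[
\pair{jw}{w_t}=\int e^{-2s}j\,\Im(\bar wf)\,ds=-\int e^{-2s}jj'\,ds=-\int e^{-2s}j^2\,ds .\qedhere
\]
\end{proof}

The indefinite terms in \eqref{V1} and \eqref{V2} cancel in the combination $V:=V_1-\frac34V_2$. This leaves
\begin{equation}\label{Vdot}
\dot V=\pair{Df}{w_t}+2\int e^{-2s}j^2\,ds=\int e^{-2s}\big(|f|^2+2j^2\big)\,ds,
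\end{equation}
which is \eqref{key}.

To obtain a functional on $H^1$ we have to replace the operator $D$ in $V_1$, which generates dilations in $r$, by a bounded function of $D$. For linear equations, bounded analytic functions of the dilation generator were used as monotone observables by Soffer \cite{So}. Let $M\ge10$. On $\C\setminus\{iy: y\in\R,\ |y|\ge M\}$ define, with the principal branch,
\[
g(z):=c_M\int_0^z(1+\tau^2/M^2)^{-2/3}\,d\tau,\qquad m(z):=\frac{z-g(z)}{1+z^2}.
\]
The constant $c_M=1+O(M^{-2})$ is chosen so that $g(\pm i)=\pm i$. The singularities of $m$ at $\pm i$ are then removable. Both functions are odd and real on $\R$. Our functional is
\begin{equation}\label{G}
G(w):=V(w)-\frac12\pair{f}{m(D)f}.
\end{equation}

\begin{lem}\label{coercive}
There is an absolute constant $C_0$ such that the following holds with $M=C_0(1+K)^{4/3}$. For a radial Schwartz solution, at each time at which $\|w\|_{H^1}\le K$,
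\[
|G(w)|\lesssim(1+K)^3\|f\|_{H^{-1}},\qquad \frac d{dt}G(w)\ge\frac14\La^2 .
\]
\end{lem}

We first deduce the proposition from this lemma.

\begin{proof}[Proof of Proposition~\ref{rigid}]
For Schwartz solutions, integrate the second inequality of Lemma~\ref{coercive} and use the first. In general, Proposition~\ref{lwp} provides radial Schwartz solutions $u_n\to u$ in $C([t_1,t_2];\dot H^1)$ with norms at most $K+1$. For each $t$ we have $f_n(t)\to f(t)$ in $H^{-1}$. Hence $F_n(t)\to F(t)$ in the sense of distributions, and $\La(t)\le\liminf_n\La_n(t)$. Fatou's lemma gives \eqref{morawetz}.
\end{proof}

\subsection{Proof of Lemma~\ref{coercive}}

We begin with the symbols.

\begin{lem}\label{symbols}
For $M$ sufficiently large, $\xi\in\R$, and $z,z'$ in the strip $|\Im z|\le1$,
\begin{gather}
|g(z)|\lesssim M,\qquad |m(z)|\lesssim(M+|z|)^{-1},\label{s1}\\
|m(z)-m(z')|\lesssim\frac{|z-z'|}{(M+|z|)(M+|z'|)},\label{s2}\\
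\Im g(\xi+i)\ge\frac12\jb{\xi/M}^{-4/3}.\label{s3}
\end{gather}
\end{lem}

\begin{proof}
The region $\Omega=\{2|\Im z|\le M+|\Re z|\}$ is star-shaped about $0$, and $|z\pm iM|\simeq M+|z|$ in it. Integration along rays gives $|g|\lesssim M$ on $\Omega$. Consequently $|m(z)|\lesssim|z|^{-1}$ for $z\in\Omega$ with $|z|\ge M/2$. By the maximum principle, $|m|\lesssim M^{-1}$ on the disc $|z|\le M/2$. So \eqref{s1} holds on all of $\Omega$.

Cauchy's estimate now gives $|\p_zm(z)|\lesssim(M+|z|)^{-2}$ on the strip. This implies \eqref{s2} when $|z-z'|\le\frac12(M+\max(|z|,|z'|))$. In the remaining case \eqref{s2} follows from \eqref{s1}.

For \eqref{s3}, note that
\[
\Im g(\xi+i)=c_M\int_0^1\Re\big(1+(\xi+iy)^2/M^2\big)^{-2/3}\,dy,
\]
and that $1+(\xi+iy)^2/M^2=\jb{\xi/M}^2(1+O(M^{-1}))$ uniformly in $\xi$ and $y\in[0,1]$.
\end{proof}

We turn to the size of $G$. From $(1+D^2)w=f+\NN(w)$ we get
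\[
V_1=\frac12\pair f{Dw}+\frac12V_2,\qquad m(D)f=Dw-g(D)w-m(D)\NN(w).
\]
Let $A(s):=\int_{-\infty}^s|w|^2$. Then $V_2=-\int Aj'\,ds=\pair f{iAw}$. Substituting in \eqref{G},
\[
G(w)=\frac12\Big\langle f\,\Big|\,g(D)w+m(D)\NN(w)-\frac i2Aw\Big\rangle .
\]
By \eqref{s1}, the second entry has $H^1$ norm $\lesssim MK+K^3$. This proves the first inequality of Lemma~\ref{coercive}.

Next, $f_t=(1+D^2)w_t-\p_t\NN(w)$ and $(1+D^2)m(D)=D-g(D)$. Since $m(D)$ is symmetric,
\[
\frac d{dt}\,\frac12\pair f{m(D)f}=\pair{Df-g(D)f}{w_t}-\pair{m(D)f}{\p_t\NN(w)} .
\]
Subtracting this from \eqref{Vdot} yields
\begin{equation}\label{Gdot}
\dot G=\pair{g(D)f}{w_t}+2\int e^{-2s}j^2\,ds+\pair{m(D)f}{2|w|^2w_t+w^2\bar w_t}.
\end{equation}
The function $\hat f$ is holomorphic and rapidly decreasing in the strip $-1\le\Im\xi\le0$, and $\hat F(\xi)=\hat f(\xi-i)$. Shifting the contour gives
\[
g(D)f=e^sg(D-i)F,\qquad m(D)f=e^sm(D-i)F .
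\]
Put $Y:=\int\jb{\xi/M}^{-4/3}|\hat F(\xi)|^2\,d\xi$, so that $Y\ge\La^2$. By \eqref{weq} and \eqref{s3}, the first term in \eqref{Gdot} is
\begin{equation}\label{mainterm}
\pair{g(D-i)F}{-iF}=\int\Im g(\xi+i)\,|\hat F(\xi)|^2\,d\xi\ge\frac12Y .
\end{equation}

The last term in \eqref{Gdot} equals $2\Im X_1+\Im X_2$, where
\[
X_1:=\int\overline{m(D-i)F}\,|w|^2F\,ds,\qquad X_2:=\int\bar w^2F\,m(D-i)F\,ds .
\]
The decay of $m$ alone is too weak to bound these by $Y$, but each has a commutator structure. Since $|w|^2$ is real,
\[
X_1-\bar X_1=\frac1{\sqrt{2\pi}}\iint\big(m(\xi+i)-m(\eta-i)\big)\,\widehat{|w|^2}(\xi-\eta)\,\overline{\hat F(\xi)}\,\hat F(\eta)\,d\xi\,d\eta .
\]
Symmetrizing in $\xi,\eta$ and using that $m$ is odd,
\[
2X_2=\frac1{\sqrt{2\pi}}\iint\big(m(\xi-i)-m(-\eta+i)\big)\,\overline{\widehat{w^2}(\xi+\eta)}\,\hat F(\xi)\,\hat F(\eta)\,d\xi\,d\eta .
\]
By \eqref{s2}, the two differences of symbols are bounded by a multiple of
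\[
\frac{\jb{\xi-\eta}}{(M+|\xi|)(M+|\eta|)}\qquad\text{and}\qquad\frac{\jb{\xi+\eta}}{(M+|\xi|)(M+|\eta|)},
\]
respectively. The inequalities of Young and H\"older then give
\begin{align*}
|\Im X_1|+|X_2|&\lesssim\big(\||w|^2\|_{H^1}+\|w^2\|_{H^1}\big)\Big\|\frac{\hat F}{M+|\xi|}\Big\|_{4/3}^2\\
&\lesssim K^2\,\big\|M^{-1}\jb{\xi/M}^{-1/3}\big\|_4^2\;Y\lesssim K^2M^{-3/2}\,Y .
\end{align*}
If $C_0$ is large, the last term in \eqref{Gdot} is therefore at most $\frac14Y$ in absolute value. Together with \eqref{mainterm} this gives $\dot G\ge\frac14Y\ge\frac14\La^2$, and Lemma~\ref{coercive} is proved.\qed

\section{The number of bubbles}\label{sec:one}

By Proposition~\ref{rigid}, the conclusions of Section~\ref{sec:cc} hold for every radial solution satisfying \eqref{bdd}. It remains to bound $N$. Implicit constants may again depend on $K$.

\begin{prop}\label{onebubble}
In Proposition~\ref{resolution} one has $N\le1$.
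\end{prop}

The orbit $Q$ is homoclinic for the static ODE, so a function which follows it twice must be forced in between. The next lemma computes the total force. It concerns a single function $w$, for which $F$ and $\La$ are defined as before.

\begin{lem}\label{neck}
For each $K$ there are $\delta,C>0$ with the following property. Let $\|w\|_{H^1}\le K$ and $\La<\infty$, and define $\Ga\in L^2$ by $\Ga+\Ga'=F$, so that $\|\Ga\|_2=\La$. Suppose that for some $\si\le-1/\delta$ and $\alpha\in\R$,
\begin{equation}\label{two}
|w(s)-e^{i\alpha}Q(s-\si)-Q(s)|\le\delta\qquad\text{for }\si\le s\le0 .
\end{equation}
Then
\begin{equation}\label{force}
\Big|\int_\si^0\Ga\,ds+4\sqrt2\,\Big|\le1+C\La^2 .
\end{equation}
\end{lem}

\begin{proof}[Proof that Lemma~\ref{neck} implies Proposition~\ref{onebubble}]
Suppose that $N\ge2$. Take $t_n\to T_+$, set $\mu_n=e^{s_N(t_n)}$, and consider
\[
w_n(t,s):=e^{-i\theta_N(t_n)}w(t_n+\mu_n^2t,\,s+\log\mu_n),\qquad0\le t\le1 .
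\]
By the bound on $e^{s_N}$, these solutions of \eqref{weq} are defined for large $n$. By scale invariance and \eqref{diss}, $\|\La_n\|_{L^2(0,1)}\to0$. Hence \eqref{mod} shows that the center and the phase of the $N$-th bubble of $w_n$ tend to zero uniformly on $[0,1]$. The center $\si_n(t)$ of its $(N-1)$-st bubble tends to $-\infty$ uniformly, and $e^{\si_n}|\dot\si_n|\lesssim\La_n$. By Proposition~\ref{resolution}, $w_n(t)\to Q$ pointwise on $(-\infty,1]$. For large $n$, moreover, \eqref{two} holds for all $t\in[0,1]$ with $\si=\si_n(t)$.

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. Define the $C^1$ function
\[
\ZZ_n(t):=\int e^sw_n\,\chi_n\,ds,\qquad\chi_n(t,s):=\vartheta(s-\si_n(t))-\vartheta(s).
\]
By dominated convergence, $\ZZ_n(0)$ and $\ZZ_n(1)$ both tend to $\int e^sQ\,(1-\vartheta)\,ds$. On the other hand, for almost every $t$, \eqref{weq} gives
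\begin{align*}
\dot\ZZ_n&=-i\int\Ga_n(\chi_n-\chi_n')\,ds-\dot\si_n\int e^sw_n\,\vartheta'(s-\si_n)\,ds\\
&=-i\int_{\si_n}^0\Ga_n\,ds+O(\La_n).
\end{align*}
By \eqref{force}, $|\dot\ZZ_n-4\sqrt2\,i|\le2+C'\La_n^2$. Integrating over $[0,1]$ and letting $n\to\infty$, we obtain $4\sqrt2\le2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{neck}]
If $\La^2\ge|\si|$, the left-hand side of \eqref{force} is at most $|\si|^{1/2}\La+4\sqrt2\le2\La^2$. We may therefore assume that $\La^2\le|\si|$. Then $e^\si\La$ is small with $\delta$.

Since $f=(e^s\Ga)'$, the function $p:=w'+e^s\Ga$ turns the static ODE into the forced system
\begin{equation}\label{system}
w'=p-e^s\Ga,\qquad p'=w-\NN(w).
\end{equation}
In particular $\|p\|_{H^1(-\infty,a)}\lesssim1+e^a\La$ for every $a$. If $q=e^{i\theta}Q(\cdot-s_0)$ and $|w-q|\le\varepsilon$ on $[a,a+1]$, then
\begin{equation}\label{pclose}
|p-q'|\lesssim\varepsilon+e^a\La\qquad\text{on }[a,a+1].
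\end{equation}
Indeed, by \eqref{system} the derivative of $p-q'$ is $O(\varepsilon)$ on this interval, and its mean is $O(\varepsilon+e^a\La)$.

As $Q(1)<1$, we have $|w|\le1$ on the neck $I:=[\si+1,-1]$ when $\delta$ is small. For $|z|\le1$ let
\[
S(z):=z\sqrt{1-|z|^2/2}.
\]
The graph $p=-S(w)$ is the local stable manifold of the unforced system. We have $Q'=-S(Q)$ on $[1,\infty)$ and $Q'=S(Q)$ on $(-\infty,-1]$. The real differential of $S$ satisfies
\[
dS(z)[S(z)]=z-\NN(z),\qquad |dS(z)-\mathrm{Id}|\lesssim|z|^2 .
\]
On $I$ we measure the distance to the stable manifold by $\beta:=p+S(w)$, and we set $b:=e^{-s}\beta$. By \eqref{system}, $\beta'=dS(w)[\beta-e^s\Ga]$. Hence
\begin{equation}\label{beq}
b'=-\Ga+O\big(|w|^2(|b|+|\Ga|)\big),\qquad w'=-S(w)+e^s(b-\Ga).
\end{equation}

We claim that
\begin{equation}\label{inner}
|b(\si+1)|\lesssim\La .
\end{equation}
Consider the first integrals of the unforced system,
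\[
h_1:=\Im\bar wp,\qquad h_2:=|p|^2-|w|^2+\tfrac12|w|^4 .
\]
They vanish at $-\infty$, and $h_1'=-e^s\Im\bar\Ga p$, $h_2'=2e^s\Re\bar\Ga p'$. So $|h_1|+|h_2|\lesssim e^\si\La$ at $s=\si+1$. In terms of $\beta$,
\[
h_1=\Im\bar w\beta,\qquad h_2=|\beta|^2-2\sqrt{1-|w|^2/2}\;\Re\bar w\beta .
\]
At $s=\si+1$ we have $\frac12\le|w|\le1$, and thus $|\beta|\lesssim e^\si\La+|\beta|^2$. By \eqref{two} and \eqref{pclose} with $a=\si$, the value $\beta(\si+1)$ is small with $\delta$. The quadratic term can therefore be absorbed, which proves \eqref{inner}.

At the other end of the neck, $|b(-1)|\lesssim1+\La$. Since $\int|w|^2\le K^2$, we can apply Gronwall's inequality to the first equation of \eqref{beq} from either end. This gives
\begin{equation}\label{bbounds}
|b(s)|\lesssim\La\,(s-\si)^{1/2},\qquad|b(s)|\lesssim(1+\La)\,|s|^{1/2},\qquad s\in I .
\end{equation}
The second equation of \eqref{beq} implies $|w|'\le-\frac12|w|+e^s(|b|+|\Ga|)$ almost everywhere. With the second bound in \eqref{bbounds},
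\[
|w(s)|^2\le|w(s)|\lesssim e^{-(s-\si)/2}+(1+\La)e^{s/2},\qquad s\in I .
\]
Multiply the two terms on the right by the two bounds in \eqref{bbounds}, in that order. For $1\le R\le|\si|-1$ we obtain
\[
\int_{\si+1}^{-R}|w|^2(|b|+|\Ga|)\,ds\lesssim\La+(1+\La)^2e^{-R/4}.
\]
Now integrate the equation for $b$ over $[\si+1,-R]$. Use \eqref{inner}, and apply Cauchy--Schwarz to $\Ga$ on $[\si,\si+1]$ and $[-R,0]$. The result is
\[
\Big|\int_\si^0\Ga\,ds+b(-R)\Big|\lesssim R^{1/2}\La+(1+\La)^2e^{-R/4}.
\]
Finally, by \eqref{two} and \eqref{pclose} with $a=-R$ and $q=Q$,
\[
b(-R)=2e^RQ'(-R)+O\big(e^R\delta+e^{2R+\si}+\La\big),
\]
and $2e^RQ'(-R)=4\sqrt2+O(e^{-2R})$. Choose $R$ large and then $\delta$ small, both in terms of $K$. The left-hand side of \eqref{force} is then at most $\frac12+C''(\La+\La^2)\le1+C\La^2$.
\end{proof}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
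Proposition~\ref{rigid} gives \eqref{diss}. Hence Proposition~\ref{resolution} applies, and $N\le1$ by Proposition~\ref{onebubble}. If $N=0$, then $T_+=\infty$ and $u$ scatters. If $N=1$, put $\la=e^{s_1}/\sqrt8$ and $\theta=\theta_1$. The square integrability of $\dot\la$ and $\la\dot\theta$ follows from \eqref{mod} and \eqref{diss}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}]
If the radiation vanishes at both endpoints, then \eqref{tildePS} and its time reverse give $\|f(t)\|_{H^{-1}}\to0$ as $t\to T_\pm$. By \eqref{morawetz}, $\La=0$ almost everywhere. So $f\equiv0$ and $u$ is static. The static solutions were classified in the proof of Lemma~\ref{PS}.

Now suppose that the trajectory is precompact modulo scaling. By symmetry it suffices to show that the radiation at $T_+$ vanishes. If $T_+=\infty$, then $v(t)=e^{it\Delta}u_++o_{\dot H^1}(1)$ tends to zero in $L^4$. The map $u\mapsto v$ is continuous and commutes with scaling, so the trajectory of $v$ is also precompact modulo scaling. Hence $v(t)\to0$ in $\dot H^1$, and $u_+=0$. If $T_+<\infty$, precompactness implies that for each $\varepsilon>0$ the sets $\{s:|w(t,s)|>\varepsilon\}$ have uniformly bounded diameter. Since $s_1(t)\to-\infty$ and $w(t)\to w^*$ pointwise, this forces $w^*=0$.
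\end{proof}

\end{document}
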